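\documentclass{article}
\usepackage{amsmath,amssymb}
\begin{document}

\title{Exponentially Complete Optical Bell Measurement\\ by Linear Fock Filtering}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The four polarization Bell states of a photon pair can be identified
unambiguously by linear optics, photon counting and feed-forward, with
failure probability at most $5e^{-N/600}$ for $N$ ancillary photons.
Previous unambiguous linear schemes reach only order $1/N$. We also prove
that no faster than exponential decay is possible, and that every linear
setup without feed-forward fails with probability at least $1/(N+2)$.
\end{abstract}

\section{Introduction}
Teleportation, dense coding and photonic quantum computation all rely on
reading out entanglement. For two photons travelling along paths $a$ and $b$,
with polarizations $H$ and $V$, the task is to tell apart the Bell states
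\begin{equation}
|\Psi_\pm\rangle=\frac{|HV\rangle\pm|VH\rangle}{\sqrt2},\qquad
|\Phi_\pm\rangle=\frac{|HH\rangle\pm|VV\rangle}{\sqrt2}.
\end{equation}
An unambiguous analyzer either names the state correctly or reports a failure.
We write $P_f$ for the failure probability averaged over the four states.

Linear elements cannot give $P_f=0$ \cite{nogo,vai}. Paris {\em et al.}\
\cite{paris} therefore placed in their interferometer a Fock filter, which
couples the photon number of one arm to a probe through a Kerr medium. Later
nonlinear analyzers use weak Kerr shifts \cite{barrett} or quantum emitters
\cite{sorter}. The nonlinearity can be avoided if the input is supplied with
further entanglement \cite{hyper} or in a many-photon code \cite{code}.
Neither option is open when one is handed two bare photons.

For bare photons and linear optics, the resource is the number $N$ of
ancillary photons. For $N=0$ the optimum is $P_f=1/2$ \cite{half}. The
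teleporter of Knill, Laflamme and Milburn (KLM) \cite{klm} uses feed-forward
and fails with probability of order $1/N$. Grice \cite{grice} reached
$P_f=1/(N+2)$ for $N=2^m-2$ without feed-forward, and Ewert and van Loock
\cite{ewert} found another family with $1/N$ scaling (see \cite{kumar} for a
recent account). Errors of order $1/N^2$ are possible if they need not be
heralded \cite{franson}. Olivo and Grosshans \cite{olivo} proved Grice's
scheme optimal among fixed interferometers that preserve polarization. To our
knowledge no scheme has improved on the $1/N$ law, and the optimum for general
interferometers has remained open.

We determine the optimal scaling with and without feed-forward. A {\em linear
analyzer} has an arbitrary ancilla of at most $N$ photons, prepared beforehand
independently of the signal. It applies a finite sequence of passive
interferometers and ideal photon counts, each of which may depend on the
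earlier counts. It is {\em static} if it consists of one interferometer
followed by counters. In Sections 2 and 3 we construct a linear analyzer with
$O(N)$ elements and
\begin{equation}
P_f\le 5\,e^{-N/600}.\label{main}
\end{equation}
In Section 4 we prove that
\begin{align}
P_f&\ge \frac1{N+2} &&\text{for every static analyzer,}\label{static}\\
P_f&\ge e^{-25(N+2)} &&\text{for every linear analyzer.}\label{adaptive}
\end{align}
Thus Grice's scheme is optimal among all static ones, while feed-forward
reduces the photon cost from $\Theta(1/P_f)$ to $\Theta(\log(1/P_f))$.

\section{Bell discrimination}
The analyzer transfers both polarization qubits to a single photon, an
operation known as state joining \cite{join}. This photon, the {\em register},
belongs to the ancilla and has nine modes $|r_a,r_b\rangle$, with both indices
taken modulo 3. We describe the transfer of photon $a$ to the index $r=r_a$.
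Photon $b$ is treated afterwards in the same way.

Write the input as $|H\rangle\psi_H+|V\rangle\psi_V$, where $\psi_H$ and
$\psi_V$ are vectors describing all other systems and
$\|\psi_H\|^2+\|\psi_V\|^2=1$. Define
\begin{equation}
H_r=|r\rangle\,\psi_H,\qquad V_r=|r\rangle\,\psi_V,\qquad
S|r\rangle=|r+1\rangle .
\end{equation}
During the transfer the unnormalized state has the form
$\sum_m|m\rangle F_m$, where $|m\rangle$ means that the signal photon is in
mode $m$. We call $F_m$ the {\em content} of that mode, and refer to a content
$\sqrt x\,F$ as $F$ with {\em weight} $x$. Initially there are two modes, with
contents $H_0$ and $V_0$. A balanced beam splitter (BS) maps contents $F,F'$
to $(F\pm F')/\sqrt2$. Beam splitters can also divide a weight between two
modes, or merge two modes of equal content into one of twice the weight.

We call a mode {\em blind} if its content is proportional to $H_r\pm V_{r'}$
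with $r\ne r'$. If the photon is absorbed from a blind mode, the state left
behind is the input with $|H\rangle$ and $|V\rangle$ replaced by the known
orthonormal states $|r\rangle$ and $\pm|r'\rangle$. Such an absorption
therefore completes the transfer exactly.

Besides beam splitters and counters we need a linear Fock filter FF$_s$, with
$s=\pm1$, whose construction is deferred to Section 3. It acts on one mode,
consumes ten ancillary photons, and signals one of three results.
\begin{center}
\begin{tabular}{|l|l|}\hline
{\sf PASS} & the content of the mode is multiplied by $\sqrt{3/4}\,S^s$\\
{\sf BLOCK} & the content of the mode is replaced by zero\\
{\sf ABSORB} & the photon is absorbed from the mode\\ \hline
\end{tabular}
\end{center}
In the first two cases the other contents are unchanged, and the whole state
acquires an amplitude that does not depend on the input. The squared moduli of
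these amplitudes add up to $1-p_0$ for {\sf PASS} and to $p_0$ for
{\sf BLOCK}, where $p_0<1/68$.

The filter is unreliable, but on a blind mode none of its results damages the
qubit. The plan is to take a very small risk in order to create blind modes of
very small weight, and then to make that weight grow geometrically at no
further risk.

The transfer proceeds in rounds. Between rounds the photon occupies four
modes, with contents
\begin{equation}
\sqrt u\,H_0,\qquad \sqrt u\,V_0,\qquad \sqrt w\,H_s,\qquad \sqrt w\,V_{-s},
\label{standard}
\end{equation}
where $u$, $w$ and $s=\pm1$ are known from the earlier counts. This state has
squared norm $u+w$. We start from $(u,w)=(1,0)$ and distinguish three cases.

{\em Seeding} ($w=0$). A fraction $\tau$ of the weight of $H_0$ is sent to
FF$_{+1}$, and the same fraction of $V_0$ to FF$_{-1}$. If both filters pass,
we have (\ref{standard}) with $s=1$ and
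\begin{equation}
(u,w)\to\big((1-\tau)u,\ \tfrac34\tau u\big).\label{seed}
\end{equation}
Otherwise the filter outputs are counted, and if they are empty we have
$(u,w)\to((1-\tau)u,0)$. If the photon is absorbed during seeding, by a filter
or a counter, we declare a failure.

{\em Growth} ($0<w<u$). A weight $v=24w/25$ is split off each of the four
modes, so that a reserve $w/25$ of $H_s$ and $V_{-s}$ stays behind. The
separated modes form two pairs, which undergo the following transformations.
The last line gives the weight of each mode.
\[
\begin{array}{ccccccc}
H_s,\,V_0&\xrightarrow{\rm BS}&H_s\pm V_0&\xrightarrow{{\rm FF}_{s}}&
H_{-s}\pm V_s&\xrightarrow{\rm BS}&H_{-s},\,V_s\\[2pt]
H_0,\,V_{-s}&\xrightarrow{\rm BS}&H_0\pm V_{-s}&\xrightarrow{{\rm FF}_{-s}}&
H_{-s}\pm V_s&\xrightarrow{\rm BS}&H_{-s},\,V_s\\[4pt]
v&&v/2&&3v/8&&3v/4
\end{array}
\]
The two rows end with the same contents because $2s=-s$ modulo 3. Each row
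uses two filters, one for each sign, and we call it {\em good} if both pass.
In a row that is not good, the last BS is omitted and the filter outputs are
counted. Let $g$ be the number of good rows.

If $g=0$ we continue with the reserve. If $g\ge1$ we merge equal outputs of
the good rows. We also mix the two reserve modes on a BS, which gives contents
$H_s\pm V_{-s}$, and count both. Unless the photon has been absorbed, the state
is again of the form (\ref{standard}), with $u\to u-v$ and
\begin{equation}
(w,s)\to\begin{cases}
(36w/25,\,-s)& g=2,\\ (18w/25,\,-s)& g=1,\\ (w/25,\,s)& g=0.
\end{cases}\label{grow}
\end{equation}
Every mode that enters a filter or a counter in this round is blind. Hence an
absorption during growth is always a success.

{\em Completion} ($w\ge u$). A weight $u$ is split off $H_s$ and off $V_{-s}$.
Three BS then produce $H_s\pm V_0$ and $H_0\pm V_{-s}$ with weight $u/2$, and
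$H_s\pm V_{-s}$ with weight $(w-u)/2$. All six modes are blind, so counting
them completes the transfer with certainty. No filter is needed.

We allow $K$ rounds of seeding or growth. If after them the photon is still
present and $w<u$, we declare a failure. To bound the two kinds of failure,
consider a fictitious process in which the photon is never absorbed and each
filter blocks independently with probability $p_0$. By the stated properties
of the filter, the true probability of a history without absorption is its
fictitious probability times $u+w$. In the fictitious process two given
filters both pass with probability $Q=(1-p_0)^2>0.97$.

By (\ref{seed}), a photon that enters a seeding round survives it with
probability $1-\tau+\frac34Q\tau$. Growth never returns to $w=0$, so the
$i$th seeding round is entered with probability at most $(1-Q)^{i-1}$. Thus
\begin{equation}
P_{\rm seed}\le\frac{1-\frac34Q}{Q}\,\tau\le0.29\,\tau .\label{pseed}
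\end{equation}

For the second kind of failure, define $G=2/\tau$ if $w=0$, $G=u/w$ if
$0<w<u$, and $G=0$ once $w\ge u$. Since $u$ never increases, a growth round
multiplies the fictitious mean of $G$ by at most
\begin{equation}
\frac{25}{36}\,Q^2+\frac{25}{18}\,2Q(1-Q)+25\,(1-Q)^2<\lambda\equiv0.76 .
\end{equation}
(The left side decreases with $Q$ and is below $0.757$ at $Q=0.97$.) After a
seeding round the mean of $G$ is at most $4/(3\tau)+0.06/\tau<2\lambda/\tau$.
So after $K$ rounds the mean is at most $2\lambda^K/\tau$. An unfinished
history has $G\ge1$ and $u+w\le2$, and the true probability of running out of
rounds is therefore
\begin{equation}
P_{\rm late}\le4\lambda^K/\tau .\label{plate}
\end{equation}
We choose $\tau=4\lambda^{K/2}$. Adding (\ref{pseed}) and (\ref{plate}) for
both photons gives, for every input,
\begin{equation}
P_f\le4.32\,\lambda^{K/2}.\label{pf}
\end{equation}
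If this choice gives $\tau\ge1$, then (\ref{pf}) holds trivially.

After two successful transfers the Bell states have become four known
orthogonal states of the register photon. Up to signs they are
\begin{equation}
\frac{|r_a,r_b'\rangle\pm|r_a',r_b\rangle}{\sqrt2},\qquad
\frac{|r_a,r_b\rangle\pm|r_a',r_b'\rangle}{\sqrt2}.
\end{equation}
Two BS send them to four different counters, so the answer is never wrong.

Each round needs at most two filters of each type. Including the register,
the ancilla thus has $80K+1$ photons. Given $N\ge1$, take
$K=\lfloor(N-1)/80\rfloor\ge N/80-1$. Since $4.32/\sqrt\lambda<5$ and
$\ln(1/\lambda)/160>1/600$, Eq.~(\ref{pf}) implies (\ref{main}).

\section{Linear Fock Filtering}
The filter is a KLM teleporter \cite{klm} with unequal amplitudes, as in
\cite{franson,grudka}. Its resource state is entangled with the register in
advance, as in gate teleportation \cite{gc}. It uses a block of twenty modes
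$d_1,\dots,d_{10},e_1,\dots,e_{10}$ and the ten-photon states
\begin{equation}
|\beta_j\rangle=d_1^\dag\cdots d_j^\dag\;e_{j+1}^\dag\cdots e_{10}^\dag
|{\bf 0}\rangle,\qquad j=0,\dots,10 .
\end{equation}
A block of type $s$ is attached to the register by the isometry
\begin{equation}
T_s=\sum_{j=0}^{10}\sqrt{p_j}\,|\beta_j\rangle\otimes S^{-sj},\qquad
p_j=p_0\,(4/3)^j .\label{T}
\end{equation}
Normalization gives $1/p_0=3[(4/3)^{11}-1]>68$.

The whole ancilla is the fixed state obtained from the register state
$|0,0\rangle$ by attaching $2K$ blocks of each type to each of the two indices.
It can be prepared off line, by repeated trials, with the heralded gates of
\cite{klm}. The isometries (\ref{T}) commute with one another and with all
operations on modes outside their own block and the register. The register is
not touched until the final readout. We may therefore calculate as though each
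block were attached just before use. Blocks that remain unused are counted
before the readout, which reveals $j$ and amounts to a known shift of the
register.

Let $d_0$ be the mode to be filtered. It holds at most one photon. We apply
the Fourier interferometer
\begin{equation}
d_l^\dag\to\frac1{\sqrt{11}}\sum_{m=0}^{10}\omega^{lm}d_m^\dag,\qquad
\omega=e^{2\pi i/11},
\end{equation}
and count its outputs. Let ${\bf n}=(n_0,\dots,n_{10})$ be the pattern found,
and $k$ its total.

Suppose that $1\le k\le10$. If $d_0$ was empty then $j=k$, and the occupied
inputs were $d_1,\dots,d_k$. Call $A_{\bf n}$ the amplitude of the pattern for
this input, so that $\sum|A_{\bf n}|^2=1$ at fixed $k$. If $d_0$ was occupied
then $j=k-1$, and the occupied inputs were $d_0,\dots,d_{k-1}$. Lowering every
input index by one multiplies the amplitude by $\omega^{-\sum_m mn_m}$.

The $e$ modes are in the same state in both cases, except for $e_k$, which is
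occupied exactly when $d_0$ was. We take $e_k$ as the output mode and remove
the known phase with a phase shifter. Because $p_{k-1}/p_k=3/4$, the
conditional operator on the mode and the register is
\begin{equation}
A_{\bf n}\sqrt{p_k}\;S^{-sk}\Big(|0\rangle\langle0|
+\sqrt{3/4}\;S^{s}\,|1\rangle\langle1|\Big).
\end{equation}
The common factor $S^{-sk}$ is known, and we absorb it by relabelling the
register modes. This is the result {\sf PASS}, and the squared amplitudes add
up to $\sum_{k=1}^{10}p_k=1-p_0$.

The total $k=0$ requires $j=0$ and $d_0$ empty. The conditional operator is
$\sqrt{p_0}\,\langle0|$, and we take a vacuum mode as output. This is
{\sf BLOCK}. The total $k=11$ requires $j=10$ and $d_0$ occupied. The operator
is proportional to $S^{-10s}\langle1|$, which after relabelling is
{\sf ABSORB}. The filter thus has all the properties used in Section 2.

\section{Optimality}
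Consider any linear analyzer. We may assume that it ends by counting all
modes, since further counts cannot spoil a conclusive result. Let $\Pi_R$ be
the measurement operator, on the two qubits, of a complete record $R$. If $R$
is conclusive then $\Pi_R$ vanishes on three Bell states, and is therefore
proportional to the projector on the fourth.

Now let photon $b$ be unpolarized, and regard it as part of the ancilla. The
enlarged ancilla has at most $N+1$ photons, and we purify it with an
inaccessible system. The measurement on photon $a$ has operators
$E_R=\frac12{\rm Tr}_b\,\Pi_R$.

For a Hermitian $2\times2$ matrix $E$, let $\Delta(E)$ be the largest
eigenvalue minus the smallest. This is a seminorm, it is unchanged by adding a
multiple of the identity, and $\Delta(E)\le{\rm Tr}\,E$ for $E\ge0$. Conclusive
records have $\Delta(E_R)=0$, while ${\rm Tr}\,\Pi_R$ sums to $4P_f$ over the
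others. Hence
\begin{equation}
\sum_R\Delta(E_R)\le2P_f .\label{leak}
\end{equation}
Both lower bounds follow from (\ref{leak}) alone. They therefore also hold for
generalized fusions \cite{fusion}, whose conclusive results may project on any
maximally entangled state.

\subsection{Static analyzers}
The following argument makes the first-moment criterion of van Loock and
L\"utkenhaus \cite{criteria} quantitative. Mean photon numbers were also used
by Knill \cite{knill} to bound postselected gates.

Let the $l$th output mode be $\alpha_{lH}a_H+\alpha_{lV}a_V$ plus a combination
of ancillary modes, and let $n_l(R)$ be its count. The signal modes hold
exactly one photon, so the cross terms in the mean count vanish. It follows
that
\begin{equation}
\sum_Rn_l(R)\,(E_R)_{ij}=\alpha_{li}^*\alpha_{lj}+\mu_l\delta_{ij},
\qquad i,j\in\{H,V\},
\end{equation}
where $\mu_l$ is the contribution of the ancilla. Applying $\Delta$ gives
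$|\alpha_{lH}|^2+|\alpha_{lV}|^2\le\sum_Rn_l(R)\Delta(E_R)$. We sum over $l$,
using unitarity on the left and $\sum_ln_l(R)\le N+2$ on the right. By
(\ref{leak}) the result is $2\le2(N+2)P_f$, which is (\ref{static}).

\subsection{Analyzers with feed-forward}
We compare the analyzer with a run in which photon $a$ is absent, and show
that the mixing of signal and ancilla grows at most exponentially with the
number of clicks.

We resolve each count of a mode $c$, with annihilator $\hat c$, into a
continuous detection over $0\le t<\infty$ \cite{jumps}. Between clicks the
unnormalized state evolves by $\exp(-t\hat c^\dag\hat c/2)$, and a click
applies $\hat c$. A record of $n$ clicks gives an operator proportional to
$|0\rangle\langle n|$, so (\ref{leak}) still holds for the refined records.
Sums over records now include integrals over click times. The operator $E$ of
a partial record is the sum of those of its continuations. Hence (\ref{leak})
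also holds for any family of mutually exclusive partial records.

A dot will denote the derivative between clicks, and a prime the value just
after a click at the present time. For a function $F$ of the record,
differentiation of the integrals over click times gives
\begin{equation}
\frac{d}{dt}\sum_RF=\sum_R(\dot F+F').\label{balance}
\end{equation}

Fix a record. Let $\phi$ be the state when photon $a$ is absent, and
$\Theta_i$ the state when it enters with polarization $i$, so that
$E_{ij}=\langle\Theta_i|\Theta_j\rangle$. Put $q=\|\phi\|^2$ and $h=q'/q$. We
consider only records with $q>0$.

Let $f_i$ be the one-photon wave function that starts as the input mode $i$,
follows the interferometers, is unchanged by clicks, and obeys
$\dot f_i=-\epsilon_ic/2$ with $\epsilon_i=\langle c|f_i\rangle$. Let
$\hat f_i$ be its annihilator, so that $[\hat c,\hat f_i^\dag]=\epsilon_i$.
Define
\begin{equation}
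\chi_i=\Theta_i-\hat f_i^\dag\phi,\qquad \xi_i=\hat f_i\phi,\qquad
\zeta_{ij}=\hat f_i\chi_j .
\end{equation}
The commutation relations give
\begin{align}
\dot\chi_i&=-\tfrac12\hat c^\dag\hat c\,\chi_i,&
\chi_i'&=\hat c\chi_i+\epsilon_i\phi,\nonumber\\
\dot\xi_i&=-\tfrac12\hat c^\dag\hat c\,\xi_i-\epsilon_i^*\hat c\phi,&
\xi_i'&=\hat c\xi_i,\label{motion}\\
\dot\zeta_{ij}&=-\tfrac12\hat c^\dag\hat c\,\zeta_{ij}-\epsilon_i^*\hat c\chi_j,&
\zeta_{ij}'&=\hat c\zeta_{ij}+\epsilon_j\xi_i,\nonumber
\end{align}
and
\begin{equation}
E_{ij}=q\langle f_i|f_j\rangle+\langle\xi_j|\xi_i\rangle
+\langle\phi|\zeta_{ij}\rangle+\langle\zeta_{ji}|\phi\rangle
+\langle\chi_i|\chi_j\rangle .\label{gram}
\end{equation}
With squared norms summed over the indices $i,j$, we introduce
\begin{equation}
L=q(2-\|f\|^2),\quad X=\|\xi\|^2,\quad Y=\sqrt q\,\|\zeta\|,\quad
W=\|\chi\|^2 .
\end{equation}
These quantities are nonnegative, vanish initially, and are unchanged by
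interferometers. We also write
\[
I=q\|\epsilon\|^2,\quad X_c=\|\hat c\xi\|^2,\quad
Y_c=\sqrt{q'}\,\|\hat c\zeta\|,\quad W_c=\|\hat c\chi\|^2 .
\]
From $\dot q=-q'$, Eq.~(\ref{motion}) and the Cauchy--Schwarz inequality,
\begin{align}
\dot L&=-hL+I,& L'&=hL,\nonumber\\
\dot X&\le-X_c+2\sqrt{IhX},& X'&=X_c,\nonumber\\
\dot Y&\le-Y_c+\sqrt{IW_c},& Y'&\le Y_c+\sqrt{IhX},\label{rates}\\
\dot W&=-W_c,& W'&\le2W_c+2I.\nonumber
\end{align}
For $\dot Y$ we used
$q'\|\zeta\|/\sqrt q+\sqrt q\,\|\hat c\zeta\|^2/\|\zeta\|\ge2Y_c$. At
$\zeta=0$ the bound holds for the right derivative.

Next we bound $I$ by evaluating (\ref{gram}) after a click. The last term then
contains the rank-one matrix $q\epsilon_i^*\epsilon_j$, for which $\Delta=I$.
The first term has $\Delta\le hL$, because the matrix
$\delta_{ij}-\langle f_i|f_j\rangle$ is positive semidefinite. For the other
terms we use the trace bound, or $\Delta(M+M^\dag)\le3\|M\|_2$ with the
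Hilbert--Schmidt norm. The triangle inequality gives
\[
I\le\Delta(E')+hL+X_c+3\big(Y_c+\sqrt{IhX}\big)+W_c+3\sqrt{IW_c}\,.
\]
Since $3\sqrt{Iy}\le I/4+9y$, it follows that
\begin{equation}
I\le2\Delta(E')+2hL+18hX+2X_c+6Y_c+20W_c .\label{I}
\end{equation}

Now set $Z=L+9X+26Y+250W$ and $\gamma=1/600$. We insert in (\ref{rates}) the
bounds $18\sqrt{IhX}\le I+81hX$, $26\sqrt{IW_c}\le I+169W_c$ and
$2\sqrt{IhX}\le I+hX$. This yields
\begin{align*}
\dot Z&\le3I-hL+81hX-9X_c-26Y_c-81W_c,\\
\gamma Z'&\le I+hL+hX+X_c+Y_c+W_c .
\end{align*}
Adding the two lines and using (\ref{I}), we find
\begin{equation}
\dot Z+\gamma Z'\le8\Delta(E')+8hL+154hX\le8\Delta(E')+18hZ .\label{Z}
\end{equation}

Let $m$ be the number of clicks and $\Lambda=\int h\,dt$, both accumulated
over all counts so far. Take $F=\gamma^me^{-18\Lambda}Z$, with $F=0$ when
$q=0$. By (\ref{Z}), $\dot F+F'\le8\gamma^m\Delta(E')$. We integrate
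(\ref{balance}) through the successive counts, using Fatou's lemma for each
limit $t\to\infty$. For fixed $m$, the records that end at their $(m+1)$th
click are mutually exclusive, so (\ref{leak}) applies to them. At the end of
the measurement we therefore have
\begin{equation}
\sum_RF\le\frac{16P_f}{1-\gamma}\le17P_f .\label{upper}
\end{equation}

At that point every mode has been counted, so $f_i=0$ and $Z\ge2q$. Moreover,
$q$ is the probability distribution of the records when photon $a$ is absent.
By (\ref{balance}), $\sum_Rq\Lambda$ and $\sum_Rqm$ grow at the same rate
$\sum_Rq'$. The final means of $\Lambda$ and $m$ are thus both at most $N+1$,
and Jensen's inequality gives
\begin{equation}
\sum_RF\ge2\,e^{-(18+\ln600)(N+1)}\ge2\,e^{-25(N+1)} .
\end{equation}
Together with (\ref{upper}), this proves (\ref{adaptive}).

\subsection{Analyzers that make errors}
Suppose that an analyzer always answers, and is wrong with mean probability
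$P_e$. Put $t_R={\rm Tr}\,\Pi_R$, and let $1-x_R$ be the expectation of
$\Pi_R/t_R$ in the announced Bell state. The trace distance between these two
states is at most $\sqrt{x_R}$, so tracing out $b$ gives
$\Delta(E_R)\le t_R\sqrt{x_R}$. Since $\sum t_R=4$ and $\sum t_Rx_R=4P_e$, the
Cauchy--Schwarz inequality gives (\ref{leak}) with $2\sqrt{P_e}$ in place of
$P_f$. Both bounds carry over. In particular a static analyzer has
$P_e\ge1/[4(N+2)^2]$, so feed-forward is needed for exponential decay even if
errors are accepted.

\section{Conclusions}
We have shown that a Bell measurement on two bare photons can be made
exponentially close to complete with no nonlinear medium. The scheme confines
all risk of damaging the qubits to a weak seeding step, and afterwards applies
its unreliable filters only to blind modes. The exponential law is optimal,
and without feed-forward nothing improves on Grice's $1/(N+2)$. Changing the
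readout of the register gives any other two-qubit projective measurement at
the same cost. Gate teleportation \cite{gc} then gives a controlled-NOT gate on
unencoded qubits with exponentially small heralded failure.

These results concern ideal components and the size of the ancilla, not the
cost of preparing it. The constants in (\ref{main}) and (\ref{adaptive}) are
far apart, and (\ref{main}) falls below the static limit only for
$N\gtrsim6300$. Also, the success rate does not share the tolerance of the
Kerr filter of \cite{paris} to inefficient detectors. If all photons are
counted at the end, a missed photon is noticed and causes no wrong answer, but
an efficiency $\eta$ multiplies the success probability by $\eta^{N+2}$. The
best exponent, and the smallest $N$ for which feed-forward helps, remain to be
found.

\end{document}
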